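# Semiclassical Bethe–Sommerfeld conjecture up to the Arnold diffusion threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A^0(hD)+\varepsilon B(x,hD)$ be a periodic operator in $\mathbb R^d$, $d\ge2$, with analytic symbols and a strongly convex energy level. We prove that it has no spectral gaps near this level if $\varepsilon\le|\log h|^{-p}$ with $p>2(d-2)$. Earlier theorems need $\varepsilon$ to be a power of $h$. In particular, for $d\ge3$ an analytic periodic medium of contrast $\varepsilon$ has no gaps below the energy $\exp(\varepsilon^{-a})$, for any $a<1/(2(d-2))$. This is the optimal exponent of classical stability. We also treat Gevrey symbols, estimate the overlap of bands, and obtain complete asymptotics of the integrated density of states. The case of $h$-independent $\varepsilon$ is not settled here.

# 1. Introduction

## 1.1. Preliminary remarks

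The Bethe–Sommerfeld conjecture says that a periodic elliptic operator in dimension $d\ge 2$ has only finitely many spectral gaps. L. Parnovski [P] proved it for Schrödinger operators with smooth potentials, and L. Parnovski and A. Sobolev [PS2] for $(-\Delta)^m+B$ with $B$ of any order less than $2m$. Our starting point is the semiclassical version due to V. Ivrii [I2]. He showed that

$$A=A^0(hD)+\varepsilon B(x,hD)\tag{1.1}$$

has no gaps near a strongly convex energy level if $\varepsilon=O(h^\vartheta)$ for some $\vartheta>0$.

In all these theorems the perturbation is smaller than the principal part by a power of the frequency. Little is known without this gain; see [Ku, §6.1.3]. M. Vorobets [V] proved the conjecture for certain separable planar media. H. Ammari, Y. Gao and J. Qiu [AGQ] disproved it for planar media with bounded measurable coefficients.

We replace the power of $h$ by a power of $|\log h|$. For a medium of contrast $\varepsilon$, the theorem of [I2] excludes gaps up to energies polynomial in $1/\varepsilon$, and ours does so up to exponentially large energies.

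Let us fix the notation. Let $\Gamma\subset\mathbb R^d$ be a lattice, $\Gamma^*=\{\theta:\theta\cdot y\in2\pi\mathbb Z\ \ \forall y\in\Gamma\}$, $\mathcal O=\mathbb R^d/\Gamma$ and $\mathcal O^*=\mathbb R^d/\Gamma^*$. We use the Weyl quantization. The symbols $A^0$ and $B$ are real, $B$ is $\Gamma$-periodic in $x$, and for some $m>0$

$$|\partial^\gamma A^0|+|\partial^\gamma B|\le C_\gamma(1+|\xi|)^m\quad\forall\gamma,\qquad A^0(\xi)\ge c|\xi|^m-C.\tag{1.2}$$

The symbol $B$ may depend on $h$ and $\varepsilon$, provided all bounds on it are uniform.

For a quasimomentum $k\in\mathcal O^*$ let $\lambda_1(k)\le\lambda_2(k)\le\dots$ be the eigenvalues of $A$ on functions with $u(x+y)=e^{ik\cdot y}u(x)$, $y\in\Gamma$. The spectrum of $A$ is the union of the *bands* $\lambda_n(\mathcal O^*)$. Put

$$\mathsf N(\lambda,k)=\#\{n:\lambda_n(k)<\lambda\},\qquad \mathsf N_y(\lambda)=(2\pi)^{-d}\int_{\mathcal O^*}\mathsf N(\lambda,k)e^{ik\cdot y}\,dk\quad(y\in\Gamma).\tag{1.3}$$

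Thus $\mathsf N_0$ is the integrated density of states.

## 1.2. Main theorem (statement)

Fix $\tau$ such that $\Sigma=\{\xi:A^0(\xi)=\tau\}$ is not empty. Our two geometric assumptions are those of [I2]. The first is *microhyperbolicity and strong convexity*:

$$\nabla A^0(\xi)\ne0\quad\text{and}\quad \operatorname{Hess}A^0(\xi)\ \text{ is definite on }T_\xi\Sigma,\qquad\forall\xi\in\Sigma.\tag{1.4}$$

Then the Gauss map takes each component of $\Sigma$ diffeomorphically onto the sphere. For a unit vector $\nu$ there are finitely many points $\xi_1,\dots,\xi_J\in\Sigma$ where $\nabla A^0$ is parallel to $\pm\nu$. Near $\xi_j$ the surface is a graph $\nu\cdot\xi=f_j(\xi_\perp)$ over $\nu^\perp$. Let $f_j''$ be the Hessian of $f_j$ at $\xi_j$. The second assumption concerns these *antipodal points*:

$$\text{for some }\nu\text{ and some numbering,}\quad f_1''\ne f_j''\quad(j=2,\dots,J).\tag{1.5}$$

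It holds automatically if $\Sigma$ is connected.

Finally, we assume that the symbols are Gevrey of order $s\ge1$ for $\xi$ near $\Sigma$:

$$|\partial^\gamma A^0|+|\partial^\gamma B|\le C^{1+|\gamma|}(\gamma!)^s\qquad\forall\gamma.\tag{1.6}$$

Analytic symbols correspond to $s=1$.

**Theorem 1.1.** *Let $d\ge2$, let (1.2) and (1.4)–(1.6) hold, and let*

$$0\le\varepsilon\le|\log h|^{-p},\qquad p>2s(d-2).\tag{1.7}$$

*Then there are $\epsilon_0,h_0>0$ such that $\operatorname{Spec}(A)\supset[\tau-\epsilon_0,\tau+\epsilon_0]$ for $0<h\le h_0$.*

**Corollary 1.2.** *Let $d\ge3$.*

*(i) Let $g(x)$ be a real symmetric, analytic, periodic matrix, and let $0<a<1/(2(d-2))$. For small $\varepsilon>0$ the spectrum of $-\operatorname{div}((I+\varepsilon g)\nabla)$ contains $[0,\exp(\varepsilon^{-a})]$.*

*(ii) Let $V$ be real, analytic and periodic, and let $p>2(d-2)$. There is $C$ such that for all $\beta\ge2$ the spectrum of $-\Delta+\beta V$ contains $[C\beta(\log\beta)^p,\infty)$.*

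*(iii) Let $m\ge1$ be an integer and $p>2s(d-2)$. Let $W(x,\xi)$ be a real periodic symbol with*

$$|\partial_x^\gamma\partial_\xi^{\gamma'}W|\le C^{1+|\gamma|+|\gamma'|}(\gamma!\,\gamma'!)^s\,\frac{(1+|\xi|)^{2m-|\gamma'|}}{(\log(2+|\xi|))^{p}}.$$

*Then $(-\Delta)^m+W(x,D)$ has finitely many spectral gaps.*

The perturbation in (iii) need not have any order less than $2m$, so it is outside the scope of [PS2].

## 1.3. Idea of the proof and the plan of the paper

If $\tau$ lies in a gap, then $\mathsf N(\tau,k)$ does not depend on $k$, and $\mathsf N_y(\tau)=0$ for all $y\ne0$. It therefore suffices to find one non-zero Fourier coefficient. This idea goes back to B. Dahlberg and E. Trubowitz [DT]; see also [HM, PS1]. There the perturbed counting function is compared with the free one, which restricts the dimension. We compute $\mathsf N_y(\tau)$ for the perturbed operator itself.

The coefficient $\mathsf N_y$ is made up of waves which have been displaced by exactly $y$, at any time up to a large power of $1/h$. We show that during such times the velocity of a wave hardly changes. So only waves moving along $\pm y$ contribute. For a suitable $y$ these waves are non-resonant, and their contribution is found by stationary phase. Propagation over such long times was used for $y=0$ and $\varepsilon=O(h^\vartheta)$ in [I1].

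Under (1.7), a finite number of gauge transformations gains only powers of $|\log h|$. We need more than $|\log h|$ of them, so we carry the methods of Nekhoroshev theory over to operators. We use averaging near periodic directions, due to P. Lochak and A. Neishtadt [L, LN]; see [MS] for the Gevrey case. The exponent $d-2$ comes from the geometric argument of A. Bounemoura and J.-P. Marco [BM] and J. Zhang and K. Zhang [ZZ]: a drifting orbit has to cross either a non-resonant zone or a double resonance. Quantum versions of Nekhoroshev's geometry for perturbations of lower order appear in [BL].

We prove the following quantitative form of Theorem 1.1.

**Theorem 1.3.** *Under the assumptions of Theorem 1.1, let $\sigma>0$. For small $h$, every $\lambda\in[\tau-\epsilon_0,\tau+\epsilon_0]$ belongs to at least $h^{-(d-1)/2+\sigma}$ bands. One of them contains the interval $[\lambda-\zeta,\lambda+\zeta]$ with $\zeta=h^{(d+1)/2+\sigma}$.*

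On the way we extend the asymptotics of [I1] to the range (1.7).

**Theorem 1.4.** *Let (1.2), (1.4), (1.6) and (1.7) hold. Uniformly for $\lambda$ near $\tau$,*

$$\mathsf N_0(\lambda)\sim\sum_{n\ge0}\kappa_n(\lambda)h^{n-d},\tag{1.8}$$

*where $\kappa_n$ are the usual Weyl coefficients of the symbol $A^0+\varepsilon B$. They are smooth in $\lambda$ with uniform bounds. In particular, for every $M$,*

$$\mathsf N_0(\lambda+\rho)-\mathsf N_0(\lambda-\rho)\le C\rho h^{-d}\qquad(h^M\le\rho\le h).\tag{1.9}$$

In Section 2 we reduce the operator to normal forms and construct cutoffs which almost commute with it. In Section 3 we prove Theorems 1.4 and 1.3 and Corollary 1.2. Section 4 discusses the limits of the results.

# 2. Reduction of operator

## 2.1. Symbols

Put $\ell=|\log h|$. After increasing $s$ slightly and multiplying $B$ by a number in $[0,1]$, we may assume that $s>1$ and $\varepsilon=\ell^{-p}$. Conditions (1.4)–(1.6) persist when $\tau$ is moved slightly, and all our estimates are uniform under such a move.

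Let $\delta>0$ be small, depending only on $d,s,p$, and put

$$\alpha=1/s,\qquad K=\ell^\delta,\qquad N=\lceil K\ell\rceil,\qquad L=(K^2\ell)^s,\qquad r_0=K\varepsilon^{1/2}.\tag{2.1}$$

Then $N^s=o(L)$, and both $e^{-cN}$ and $e^{-cL^\alpha}$ are $O(h^\infty)$.

We identify operators with their Weyl symbols. Let $\mathcal S$ be the class of periodic symbols each of whose derivatives is bounded by some power of $\ell$. A *cutoff* is a symbol which stays in $\mathcal S$ after multiplication by any polynomial in $\xi$. We use the following notation.

- $F\approx G$ means $\|F-G\|=O(h^\infty)$.
- $F\equiv G$ on $X\subset\mathbb R^d$ means that all derivatives of $F-G$ are $O(h^\infty)$ for $\xi\in X$. The set $X$ may depend on $h$.
- $F$ *lives in* $X$ if $F\equiv0$ outside $X$.
- $\mathsf B(\xi,r)$ is the ball with centre $\xi$ and radius $r$.

Powers of $\ell$ are $O(h^{-\vartheta})$ for every $\vartheta>0$, so the standard calculus [DS, Zw] applies to $\mathcal S$. We need three facts from it.

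(a) The expansion of a product is local. If one factor is a cutoff, and at each point of phase space some factor is $\equiv0$, then the product is $\approx0$.

(b) Let the support and the derivatives of $f$ be bounded by powers of $\ell$. Let $H$ be either $A$, or a real symbol in $\mathcal S$ plus a linear function of $\xi$. Then $f(H)\in\mathcal S$, and $f(A)$ is a cutoff. The symbol of $f(H)$ is $f(H(x,\xi))$ plus an asymptotic series in which each term contains a factor $f^{(n)}(H(x,\xi))$ with $n\ge1$.

(c) (Egorov's theorem.) Let $r$ lie between $1$ and a negative power of $\ell$, and put

$$\eta=(\xi-\xi_0)/r,\qquad\hbar=h/r.$$

Let $\chi(x,\eta)$ be real, periodic in $x$, and $o(1)$ with all derivatives. Then conjugation by $e^{i\chi/\hbar}$ preserves cutoffs. It moves the sets where a cutoff is $\equiv0$ or $\equiv1$ by $o(1)$ in $\eta$.

To make $N$ steps of averaging we need a finer class. Consider symbols which are also $2\pi\mathbb Z^d$-periodic in $\eta$, and put

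$$f=\sum_{w\in\Gamma^*\times\mathbb Z^d}f_we^{iw\cdot(x,\eta)},\qquad\|f\|_b=\sum_w|f_w|e^{b|w|^\alpha}.$$

The operator norm of $f$ is at most $\|f\|_0$. We write $f=O_{\mathcal G}(a)$ if $\|f\|_b\le Ca$ with $b,C>0$ independent of $h$. This is equivalent to uniform Gevrey bounds for $f/a$. Such bounds are preserved by differentiation, by pointwise products, and by taking the reciprocal of a function bounded away from zero.

Let $\{f,g\}$ be the exact symbol of $\frac i\hbar[f,g]$. Then $\{v\cdot\eta,f\}=v\cdot\partial_xf$, and

$$\{f,g\}_w=\sum_{u+u'=w}c(u,u')f_ug_{u'},\qquad c(u,u')=\tfrac2\hbar\sin\bigl(\tfrac\hbar2\,u\wedge u'\bigr),$$

where $u\wedge u'$ is the symplectic product with the appropriate sign. Hence

$$|c(u,u')|\le\min(|u||u'|,\ |u||w|,\ |u'||w|).\tag{2.2}$$

For $f,g=O_{\mathcal G}(1)$ this bracket differs from the Poisson bracket by $O_{\mathcal G}(\hbar^2)$.

**Lemma 2.1.** *If $0<b_0\le b'<b$, then $\|\{f,g\}\|_{b'}\le C(b-b')^{-s}\|f\|_b\|g\|_b$, with $C$ depending only on $b_0$ and $s$.*

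*Proof.* By symmetry consider the terms with $|u|\le|u'|$. Concavity gives $|w|^\alpha\le|u'|^\alpha+\alpha|u|^\alpha$. Now use $|c|\le|u||w|$ together with

$$|u|\le Ce^{b_0(1-\alpha)|u|^\alpha},\qquad|w|\le C(b-b')^{-s}e^{(b-b')|w|^\alpha}.\qquad\square$$

**Lemma 2.2.** *Let $\chi=O_{\mathcal G}(1/K)$ be real and let $f=O_{\mathcal G}(1)$. Then $f_t=e^{it\chi/\hbar}fe^{-it\chi/\hbar}$ is $O_{\mathcal G}(1)$, uniformly for $0\le t\le1$.*

*Proof.* By Egorov's theorem $f_t$ is smooth. It is periodic in both variables and satisfies $\partial_tf_t=Df_t$ with $D=\{\chi,\cdot\}$. On the $l^2$ space of Fourier coefficients $D$ is skew-symmetric.

Fix a small $b>0$. For a large number $M$ put

$$\psi(w)=\min(1+|w|,M)^\alpha,\qquad e_t(w)=e^{b(1-t/2)\psi(w)}.$$

Let $w=u+w'$ and $z=1+\min(|w|,|w'|)$. The difference $|\psi(w)-\psi(w')|$ vanishes if $z\ge M$. Otherwise it is at most $\min(|u|^\alpha,|u|z^{\alpha-1})$. By (2.2),

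$$|c(u,w')|\,\Bigl|\frac{e_t(w)}{e_t(w')}-1\Bigr|\le b|u|^2e^{b|u|^\alpha}\psi(w)^{1/2}\psi(w')^{1/2}.$$

Schur's test, applied to $e_tDe_t^{-1}-D$, now gives

$$\frac d{dt}\|e_tf_t\|_{l^2}^2\le(-b+C\|\chi\|_{2b})\,\|\psi^{1/2}e_tf_t\|_{l^2}^2\le0.$$

Letting $M\to\infty$ we get $\|f_t\|_{b/3}\le C\|f\|_b$. $\square$

## 2.2. Models and confinement

From now on all radii are $o(1)$ and are bounded below by a negative power of $\ell$. A *model* at $(\xi_0,r)$ with *velocity* $v$, $|v|\asymp1$, is an operator

$$H=a+r\bigl(v\cdot\eta+rP(x,\eta)\bigr),\qquad a\in\mathbb R,\quad P=O_{\mathcal G}(1)\ \text{real}.\tag{2.3}$$

It is *convex* if, for some $\xi_*\in\Sigma$,

$$v=\nabla A^0(\xi_*)+o(1),\qquad P=\tfrac12\eta\cdot\operatorname{Hess}A^0(\xi_*)\eta+o(1)\quad\text{in }C^\infty\text{ for }|\eta|\le1.$$

By (1.4) a convex model satisfies

$$|P|+C(v\cdot\eta)^2\ge c|\eta|^2-o(1)\qquad(|\eta|\le1).\tag{2.4}$$

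Let $\xi_0\in\Sigma$ and $r^2\ge\varepsilon$. By Taylor's formula and (1.6), for $|\eta|\le2$ the symbol of $A$ has the form (2.3) with $v=\nabla A^0(\xi_0)$ and a uniformly Gevrey $P$. Multiply $P$ by a Gevrey function equal to $1$ for $|\eta|\le1$ and supported in $|\eta|<2$, and extend it periodically in $\eta$. We obtain *the model of $A$ at $(\xi_0,r)$*. It coincides with $A$ on $\mathsf B(\xi_0,r)$, and

$$P=Q(\eta)+O_{\mathcal G}(\varepsilon/r^2),\qquad Q=O_{\mathcal G}(1).\tag{2.5}$$

It is convex if $\varepsilon=o(r^2)$. The same construction will be applied to transformed operators.

Let $H$ be $A$ or a model, and let $X\subset X'$. We say that $H$ *confines $X$ to $X'$* if there is a cutoff $F$ such that

$$F\equiv1\text{ on }X,\qquad F\text{ lives in }X',\qquad[H,F]\approx0.$$

**Lemma 2.3.** *(i) If in addition $H'\equiv H$ on $X'$, then $H'$ also confines $X$ to $X'$, and for every $M$*

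$$e^{-itH/h}F\approx Fe^{-itH'/h}\qquad(|t|\le h^{-M}).\tag{2.6}$$

*(ii) If $H$ confines $X_i$ to $X_i'$, uniformly for $O(\ell^C)$ indices $i$, then it confines $\bigcup X_i$ to $\bigcup X_i'$.*

*Proof.* (i) By (a), $(H-H')F\approx0\approx F(H-H')$. So $HF\approx FH'$, and Duhamel's formula gives (2.6).

(ii) Let $S=\sum F_iF_i^*$. Then $S\ge0$, $[H,S]\approx0$, and $S$ lives in $\bigcup X_i'$. On $\bigcup X_i$ its symbol is at least $1-o(1)$. Take $f\in C_0^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put $F=1-f(S)$.

This is a function of $S$ multiplied by $S$, so it is a cutoff. By (b) it has the required localization. Finally $[H,F]\approx0$, because $\|[H,e^{itS}]\|\le|t|\,\|[H,S]\|$. $\square$

## 2.3. Reduction near a periodic direction

**Proposition 2.4.** *Let $H$ be a convex model with velocity $v=y/T$, where $y\in\Gamma$ and $0<rT\le1/L$. Then there is a real $\chi=O_{\mathcal G}(1/L)$ such that*

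$$e^{i\chi/\hbar}He^{-i\chi/\hbar}\approx H^\natural=a+r(v\cdot\eta+rZ),\qquad v\cdot\partial_xZ=0,$$

*where $H^\natural$ is a convex model with the same $\xi_*$.*

*Proof.* We first solve the problem for $v\cdot\eta+t\,rP$ in formal power series in $t$. Let $\chi=\sum_{n\ge1}t^n\chi_n$, $D=\{\chi,\cdot\}$ and $Y=-v\cdot\partial_x\chi$. Then

$$e^D(v\cdot\eta+t\,rP)=v\cdot\eta+Y+W,\qquad W=t\,rP+\sum_{j\ge1}D^j\Bigl(\frac{t\,rP}{j!}+\frac Y{(j+1)!}\Bigr).\tag{2.7}$$

The coefficient $W_n$ involves only $\chi_1,\dots,\chi_{n-1}$. Let $Z_n$ be the sum of its harmonics $e^{i\theta\cdot x}$ with $\theta\cdot y=0$. Let $\chi_n$ be the solution of $v\cdot\partial_x\chi_n=W_n-Z_n$ which has no such harmonics. Then $Y_n+W_n=Z_n$. All divisors satisfy $|\theta\cdot v|\ge2\pi/T$. So in each of our norms $\|Y_n\|,\|Z_n\|\le\|W_n\|$ and $\|\chi_n\|\le T\|W_n\|$.

Next we estimate the coefficients. Choose $b$ with $w_1:=\|rP\|_b=O(r)$. For $0\le n\le2N+1$ let $\|\cdot\|_{(n)}$ be the norm with parameter $b(1-\frac n{5N})$. By Lemma 2.1,

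$$\|\{f,g\}\|_{(n+1)}\le\Lambda\|f\|_{(n)}\|g\|_{(n)},\qquad\Lambda=CN^s.$$

By induction on $n\le N$, formula (2.7) gives $\|W_n\|_{(n)}\le w_n$, where $w=\sum w_nt^n$ solves

$$w=w_1t+2w\sum_{j\ge1}(\Lambda Tw)^j.$$

The function $u=\Lambda Tw$ satisfies $u=z+2u^2/(1-u)$ with $z=\Lambda Tw_1t$. So it is a fixed function of $z$, analytic near $0$. Hence, for all $n$,

$$w_n\le Cr\,\varsigma^{\,n-1},\qquad\varsigma=C\Lambda Tr=O(N^s/L)=o(1).$$

Now put $t=1$, $\chi=\sum_{n\le N}\chi_n$ and $rZ=\sum_{n\le N}Z_n$. Then $\chi=O_{\mathcal G}(rT)$. Expand $e^{i\chi/\hbar}(v\cdot\eta+rP)e^{-i\chi/\hbar}$ by Taylor's formula up to $D^N$. By unitarity, the operator norm of the remainder is at most $\|D^NY+D^{N+1}(rP)\|_0$.

In the Taylor polynomial the terms of degree at most $N$ add up to $v\cdot\eta+rZ$. Each other term, and each term of the remainder, has degree greater than $N$. It contains at most $N+1$ brackets of symbols already estimated in $\|\cdot\|_{(N)}$, so it can be estimated in $\|\cdot\|_{(2N+1)}$ by the same majorant. Together these terms are $O(\sum_{n>N}w_n)=O(\varsigma^N)=O(h^\infty)$.

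Finally, $Z$ is an average of $x$-translates of $P$ plus $O_{\mathcal G}(\varsigma)$. So $H^\natural$ is convex. $\square$

**Corollary 2.5.** *Let $H$ be a convex model at $(\xi_0,r)$. Suppose that $|Tv-y|=o(rT)$ and $0<rT\le1/L$ for some $y\in\Gamma$. Then $H$ confines $\mathsf B(\xi_0,cr)$ to $\mathsf B(\xi_0,r)$, with a fixed small $c>0$.*

*Proof.* We have $v-y/T=o(r)$. For $|\eta|\le1$ we may therefore move the term $(v-y/T)\cdot\eta/r$ into $P$ without losing convexity. By Lemma 2.3(i) we may thus assume that $v=y/T$.

Let $f\in C_0^\infty$ equal $1$ near $0$ and have small support. Let $\psi(\eta)$ equal $1$ for $|\eta|\le\frac12$ and vanish for $|\eta|\ge\frac34$. Put

$$F=f(Z)\,f(v\cdot\eta)\,\psi.$$

The first two factors commute with $H^\natural$. By (2.4) for $Z$, their product is $\equiv0$ for $\frac12\le|\eta|\le1$. The commutator $[H^\natural,\psi]$ lives in this set, so $[H^\natural,F]\approx0$. Also $F\equiv1$ for $|\eta|\le2c$. By (c), the cutoff $e^{-i\chi/\hbar}Fe^{i\chi/\hbar}$ has the required properties. $\square$

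## 2.4. Non-resonant points

Let $r_0\le r\le1/K$. Let $C_0\ge2+\sup|\nabla Q|$ be a uniform constant, with $Q$ from (2.5). We call $\xi_0\in\Sigma$ *$r$-non-resonant* if

$$|\theta\cdot\nabla A^0(\xi_0)|\ge C_0r|\theta|\qquad\forall\theta\in\Gamma^*,\ 0<|\theta|\le K.\tag{2.8}$$

**Proposition 2.6.** *Let $\xi_0$ be $r$-non-resonant and let $H$ be the model of $A$ at $(\xi_0,r)$.*

*(i) For each fixed $n$ there is a finite product $U$ of operators $e^{i\chi/\hbar}$, with real $\chi=O_{\mathcal G}(1/K)$, such that*

$$H':=UHU^*=E(\xi)+r^2O_{\mathcal G}(K^{-n}),$$

*where $E=\tau+r(v\cdot\eta+rQ'(\eta))$ and $Q'=Q+O_{\mathcal G}(1/K)$.*

*(ii) Let $R$ be an integer with $KL/r\le R\le\ell^C$, and let $n$ be large enough. For every $\xi'\in\mathsf B(\xi_0,r/2)$, the operator $H'$ confines $\mathsf B(\xi',cR^{-d})$ to $\mathsf B(\xi',CK/R)$.*

*(iii) The operator $A$ confines $\mathsf B(\xi_0,r/4)$ to $\mathsf B(\xi_0,r)$.*

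*Proof.* (i) Suppose that we have reached $v\cdot\eta+r(Q_j(\eta)+P_j)$ with $Q_j=Q+O_{\mathcal G}(1/K)$ and

$$P_j=\sum_\theta p_\theta(\eta)e^{i\theta\cdot x}=O_{\mathcal G}(K^{-j}).$$

For $j=1$ this holds by (2.5). Put

$$\chi=\sum_{0<|\theta|\le K}\frac{r\,p_\theta(\eta)e^{i\theta\cdot x}}{i\theta\cdot(v+r\nabla Q_j(\eta))}.$$

Each denominator, divided by $r|\theta|$, has modulus at least $1$ and a uniformly Gevrey gradient. So $\chi=O_{\mathcal G}(K^{-j})$. The harmonics of $P_j$ with $|\theta|>K$ add up to $O_{\mathcal G}(e^{-cK^\alpha})$. Therefore

$$Y:=\{\chi,v\cdot\eta+rQ_j\}=-r(P_j-p_0)+r\,O_{\mathcal G}(K^{-j-1}).$$

With $D=\{\chi,\cdot\}$, conjugation by $e^{i\chi/\hbar}$ produces

$$v\cdot\eta+r(Q_j+P_j)+Y+\int_0^1e^{tD}\bigl((1-t)DY+rDP_j\bigr)\,dt.$$

By Lemmas 2.1 and 2.2 the integral is $r\,O_{\mathcal G}(K^{-2j})$. This completes the step, with $Q_{j+1}=Q_j+p_0$.

(ii) Let $v'=\nabla E(\xi')$. Write $v'$ in a basis of $\Gamma$ and apply Dirichlet's theorem to the ratios of its coordinates to the largest one. We get $y\in\Gamma$ and $T$ with

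$$c\le T\le CR^{d-1},\qquad|Tv'-y|\le C/R.$$

Put $r'=K/(TR)$. Then $|Tv'-y|=o(r'T)$, $r'T\le1/L$, and $cR^{-d}\le r'\le CK/R=o(r)$. If $K^{-n}=o(R^{-2d})$, the model of $H'$ at $(\xi',r')$ is convex. Apply Corollary 2.5 and Lemma 2.3(i).

(iii) By (ii) and Lemma 2.3(ii), $H'$ confines $\mathsf B(\xi_0,r/2)$ to $\mathsf B(\xi_0,2r/3)$. Conjugate back by $U$, and use (c) and Lemma 2.3(i). $\square$

## 2.5. Resonant points

We do not analyse all resonant points. Instead we cut $\Sigma$ into small cells whose walls cannot be crossed.

Fix a prime $q\in[K^{d+2},2K^{d+2}]$. For small $\delta$ we have $K^{d+4}r_0=o(1)$ and $q=o(L)$. Let $v_1,\dots,v_d$ be the coordinates of $v=\nabla A^0(\xi)$ in a fixed basis of $\Gamma$. We call $\xi\in\Sigma$ a *wall point* if

$$qv_i=jv_l\quad\text{for some }i\ne l\text{ and some integer }j\text{ with }q\nmid j,\ |j|\le2q.\tag{2.9}$$

**Proposition 2.7.** *If $\xi_0$ is a wall point, then $A$ confines $\mathsf B(\xi_0,r_0/4)$ to $\mathsf B(\xi_0,o(1/q))$.*

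*Proof.* If $\xi_0$ is $r_0$-non-resonant, this is Proposition 2.6(iii). Otherwise there is a non-zero integer vector $(n_1,\dots,n_d)$ of length $O(K)$ with

$$\textstyle\sum n_iv_i=O(Kr_0).\tag{2.10}$$

The coefficient vector of (2.9) is primitive and has an entry $q\gg K$. So the relations (2.9) and (2.10) are independent. Their $2\times2$ minors are integers of size $O(K^{d+3})$. Let $\Delta\ne0$ be one of them, and let $I$ be the set of the $d-2$ columns not used in $\Delta$. By Cramer's rule, for the two indices $a\notin I$,

$$\Delta v_a=\sum_{i\in I}m_{ai}v_i+O(K^{d+3}r_0),\qquad m_{ai}\in\mathbb Z,\quad m_{ai}=O(K^{d+3}).\tag{2.11}$$

Put $K_1=K^{d+4}$. Since $|v|\asymp1$, some $i\in I$ has $|v_i|\ge1/K_1$. In particular, this case does not occur for $d=2$.

Let $d\ge3$ and $R=\lceil KK_1L\rceil$. We claim that for small $\delta$

$$r_0\le K_1^{-2}R^{2-d}.\tag{2.12}$$

Indeed, the left side is $\ell^{-p/2+\delta}$ and the right side is $\ell^{-s(d-2)-O(\delta)}$. This is where $p>2s(d-2)$ is used.

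Apply Dirichlet's theorem to the $d-3$ ratios of the numbers $v_i$, $i\in I$, to the largest of them. It gives $T_1\in[c,K_1R^{d-3}]$ such that each $T_1v_i$, $i\in I$, is within $1/R$ of an integer. Put $T=|\Delta|T_1$, so that $c\le T\le K_1^2R^{d-3}$. By (2.11) and (2.12) there is $y\in\Gamma$ with $|Tv-y|\le K_1/R$.

Take $r=KK_1/(TR)$. Then

$$|Tv-y|=o(rT),\qquad rT\le1/L,\qquad Kr_0\le r\le C/L.$$

The model of $A$ at $(\xi_0,r)$ is convex, and Corollary 2.5 applies. $\square$

**Proposition 2.8.** *For every $\xi_0\in\Sigma$, the operator $A$ confines the set*

$$X(\xi_0)=\{\xi:|\xi-\xi_0|\le c/q,\ \operatorname{dist}(\xi,\Sigma)\le cr_0\}$$

*to $\mathsf B(\xi_0,C/q)$.*

*Proof.* Let $v_l$ be the coordinate of $\nabla A^0(\xi_0)$ of largest modulus. By (1.4), the ratios $u_i=v_i/v_l$, $i\ne l$, are local coordinates on $\Sigma$ near $\xi_0$, with uniform bounds. Choose integers $j_i^\pm$, not divisible by $q$, with $1\le\pm(j_i^\pm-qu_i(\xi_0))\le3$.

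Let $\Omega\subset\Sigma$ be the cell $\{j_i^-\le qu_i\le j_i^+\ \forall i\ne l\}$. Its diameter is $O(1/q)$. Its boundary consists of wall points and lies at distance $\asymp1/q$ from $\xi_0$. We use three cutoffs.

- By Proposition 2.7 and Lemma 2.3(ii), there is $F_0$ with $[A,F_0]\approx0$ which is $\equiv1$ within distance $r_0/8$ of $\partial\Omega$ and lives within distance $o(1/q)$ of $\partial\Omega$.
- Let $\psi(\xi)$ equal $1$ within distance $r_0/40$ of $\Omega$ and vanish beyond distance $r_0/20$.
- Let $\Phi=f((A-\tau)/r_0)$, where $f=1$ near $0$. Since $\varepsilon=o(r_0)$, we can take the support of $f$ so small that $\Phi$ lives within distance $r_0/80$ of $\Sigma$.

Put $F=\psi(1-F_0)\Phi$. It is $\equiv1$ on $X(\xi_0)$ and lives in $\mathsf B(\xi_0,C/q)$. Also

$$[A,F]\approx[A,\psi](1-F_0)\Phi.$$

Suppose that $\xi\in\operatorname{supp}\nabla\psi$ is within $r_0/80$ of $\Sigma$. Its distance from $\Omega$ is between $r_0/40$ and $r_0/20$. The nearest point of $\Omega$ cannot be an interior point, because it would then be the normal projection of $\xi$ to $\Sigma$. So $\xi$ is within $r_0/20$ of $\partial\Omega$, where $1-F_0\equiv0$. By (a), $[A,F]\approx0$. $\square$

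# 3. Proof of Theorems 1.3 and 1.4

## 3.1. Propagation

Let $(\mathcal T_yu)(x)=u(x+y)$. For a periodic operator $G$ with fibres $G(k)$, the trace per unit volume is

$$\operatorname{Tr}G=(2\pi)^{-d}\int_{\mathcal O^*}\operatorname{tr}G(k)\,dk=|\mathcal O|^{-1}\int_{\mathcal O}G(x,x)\,dx.$$

It is cyclic, and $\operatorname{Tr}(f(A)\mathcal T_y)=\int f\,d\mathsf N_y$. If $\Psi$ is a cutoff, then $|\operatorname{Tr}(G\Psi)|\le Ch^{-d-1}\|G\|$. So errors $\approx0$ are negligible in all the traces below.

**Proposition 3.1.** *Let $H$ confine $X$ to $\mathsf B(\xi_0,r)$ and coincide on this ball with a model of velocity $v$. Let $\Psi$ be a cutoff living in $X$, and let $y\in\Gamma$. There is $C_1$ such that, for every $M$,*

$$\operatorname{Tr}(e^{-itH/h}\Psi\mathcal T_y)=O(h^\infty)\quad\text{if }\ |t|\le h^{-M}\ \text{ and }\ |y-tv|\ge C_1r|t|+h^{1/5}.$$

*Proof.* Let $F$ be the confining cutoff and $H_1$ the model. We have $\Psi\approx F\Psi$. By (2.6) we may replace $e^{-itH/h}\Psi$ by $Fe^{-itH_1/h}\Psi$. We may also drop the harmonics of $P$ with $|w|>h^{-1/4}$.

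For $w=(\theta,n)$ the operator $e^{iw\cdot(x,\eta)}$ is a shift by $\hbar n$ times a unimodular function. Let $e$ be a unit vector and $\varkappa=h^{-1/2}$. Then

$$\|e^{\varkappa e\cdot x}Pe^{-\varkappa e\cdot x}-P\|\le\sum_w|P_w|\bigl(e^{\varkappa\hbar|w|}-1\bigr)\le C\varkappa\hbar.$$

So the imaginary part of $e^{\varkappa e\cdot x}(H_1/h)e^{-\varkappa e\cdot x}$ is $\varkappa(e\cdot v+O(r))$. It follows that

$$\|e^{\varkappa e\cdot x}e^{-itH_1/h}e^{-\varkappa e\cdot x}\|\le\exp\bigl(\varkappa(t\,e\cdot v+Cr|t|)\bigr).\tag{3.1}$$

The kernel of $Fe^{-itH_1/h}\Psi\mathcal T_y$ at $(x,x)$ is the matrix element of $e^{-itH_1/h}$ between $\Psi(\cdot,x-y)$ and $\overline{F(x,\cdot)}$. These functions have norms $O(h^{-d})$. Up to $O(h^\infty)$ they are supported within $h^{1/4}$ of $x-y$ and $x$ respectively. Take $e$ in the direction of $y-tv$. By (3.1) the matrix element is at most

$$Ch^{-2d}\exp\bigl(-\varkappa(|y-tv|-Cr|t|-2h^{1/4})\bigr)+O(h^\infty)=O(h^\infty).\qquad\square$$

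*Proof of Theorem 1.4.* Let $\varphi\ge0$ be a fixed smooth function, equal to $1$ near $\tau$ and with small support. Split $\varphi$ into pieces supported in intervals of length $r_0/K$, and take a partition of unity in $\xi$ at scale $c/q$. This writes $\varphi(A)$ as a sum of $O(\ell^C)$ cutoffs. Each lives in a set $X(\xi_0)$ associated with an energy near $\tau$. Propositions 2.8 and 3.1 with $y=0$ give, for any fixed $t_0>0$ and $M$,

$$\operatorname{Tr}(e^{-itA/h}\varphi(A))=O(h^\infty)\qquad(t_0\le|t|\le h^{-M}).\tag{3.2}$$

For small times we use the standard consequence of microhyperbolicity; see [I1, (1.8)] and [DS, Chapters 10 and 12]. Let $\vartheta$ be a Schwartz function whose Fourier transform is supported close enough to $0$, and put $\vartheta_\rho=\rho^{-1}\vartheta(\cdot/\rho)$. Then $\vartheta_h*(\varphi\,d\mathsf N_0)=O(h^{-d})$, uniformly over bounded sets of such $\vartheta$. If $\hat\vartheta=1$ near $0$, this convolution has a complete expansion in powers of $h$. Where $\varphi=1$, the expansion is $\sum\kappa_n'h^{n-d}$.

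By (3.2), both statements remain true with $\vartheta_\rho$ in place of $\vartheta_h$, for $h^M\le\rho\le h$. Taking $\vartheta\ge0$ with $\vartheta(0)>0$ gives (1.9). Now take $\hat\vartheta=1$ near $0$ and integrate the expansion. The bound just proved shows that smoothing changes the distribution function of $\varphi\,d\mathsf N_0$ by $O(\rho h^{-d})$. The lower part of the spectrum contributes the trace of a fixed smooth function of $A$, which has a complete expansion. Since $M$ is arbitrary, (1.8) follows. $\square$

## 3.2. Choosing $y$

Condition (1.5) is open in $\nu$. So we may assume that $\nu$ is Diophantine:

$$|\theta\cdot\nu|\ge c|\theta|^{-d}\qquad\forall\theta\in\Gamma^*\setminus0.$$

Put

$$r_1=K^{-d-3/2},\qquad L_1=L^{d+2},\qquad r_2=1/(L_1L^2).$$

Then $1/q=o(r_1)$, and the points $\xi_1,\dots,\xi_J$ are $r_1$-non-resonant. Choose $y_0\in\Gamma$ with $y_0=L_1\nu+O(1)$. Since $|\theta\cdot y_0|\ge cL_1|\theta|^{-d}-C|\theta|$,

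$$\theta\cdot y_0\ne0\qquad\text{for }\theta\in\Gamma^*,\ 0<|\theta|\le L.\tag{3.3}$$

We call $y\in\Gamma$ *admissible* if $1\le|y|\le1/h$ and its angle with $y_0$ is at most $r_2/K$.

Apply Proposition 2.6 at each $(\xi_j,r_1)$ with $R=\lceil K^2/r_2\rceil$. Take $n$ so large that part (ii) holds and $\rho_0:=K^{-n}$ is both $o(r_0)$ and $o(r_2^2)$. We obtain operators $U_j$ and $H_j=E_j+O(\rho_0)$. On $\mathsf B(\xi_j,r_1)$,

$$\partial^\gamma(E_j-A^0)=o(r_1^{2-|\gamma|}).$$

So in this ball the surface $\{E_j=\tau\}$ is strongly convex, with a uniformly bi-Lipschitz Gauss map. It contains exactly one point $\xi_j'$ where $\nabla E_j$ is parallel to $\pm y_0$, and $\xi_j'=\xi_j+o(r_1)$.

The model of $H_j$ at $(\xi_j',r_2)$ is convex. Its velocity is $\pm y_0/T$ with $T\asymp L_1$, so Proposition 2.4 applies. By (3.3), all non-zero $x$-harmonics of the resulting $Z$ have $|\theta|>L$, and they add up to $O(e^{-cL^\alpha})=O(h^\infty)$. Thus the normal form is $\approx\tilde E_j(hD)$ for a function $\tilde E_j$ of $\xi$ alone.

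In the variables $\eta=(\xi-\xi_j')/r_2$, split along and across $y_0$, the surface $\{\tilde E_j=\tau\}$ is a graph

$$\eta_\parallel=r_2\phi_j(\eta_\perp),\qquad\phi_j=\tfrac12\eta_\perp\cdot f_j''\eta_\perp+o(1)\quad\text{in }C^\infty\text{ for }|\eta_\perp|\le\tfrac12.\tag{3.4}$$

For $y$ in a cone of aperture $cr_2$ around $y_0$, let $S_j(y)$ be the unique critical value of $y\cdot\xi$ on this surface. The function $S_j$ is homogeneous of degree one. For $|y|\asymp|y_0|$ its derivatives are bounded by powers of $\ell$. By the formula for the Hessian of a Legendre transform, for any fixed vector $e$,

$$\partial_e^2S_j(y_0)=-|y_0|^{-1}\bigl(e_\perp\cdot(f_j'')^{-1}e_\perp+o(1)\bigr).\tag{3.5}$$

## 3.3. Asymptotics of $\mathsf N_y$

**Proposition 3.2.** *There are non-zero constants $a_1,\dots,a_J$ such that, uniformly for admissible $y$,*

$$\mathsf N_y(\tau)=h^{-\frac{d-1}2}|y|^{-\frac{d+1}2}\Bigl(\sum_{j=1}^Ja_je^{iS_j(y)/h}+o(1)\Bigr).\tag{3.6}$$

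*Proof.* The factor in front is at least $h$, so errors $O(h^2)$ may be ignored. Let $g$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put

$$g_\rho(\lambda)=g((\lambda-\tau)/\rho),\qquad G=g_\rho-g_{\rho_0},\qquad\rho=h^{d+2}.$$

By (1.9), $\mathsf N_y(\tau)=\operatorname{Tr}(g_\rho(A)\mathcal T_y)+O(h^2)$. Since $A$ is bounded below, $g_{\rho_0}(A)$ is a cutoff. Its kernel is therefore $O(h^\infty)$ at distance $|y|\ge1$ from the diagonal. Hence

$$\mathsf N_y(\tau)=\operatorname{Tr}(G(A)\mathcal T_y)+O(h^2).$$

Write $G(\lambda)=\int\tilde G(t)e^{-it\lambda/h}dt$. The integral of $|\tilde G|$ is polynomially bounded in $1/h$, and its part over $|t|\ge h^{-d-2}$ is $O(h^\infty)$. So we can apply (2.6) and Proposition 3.1 under the integral sign. Fix also $f\in C_0^\infty$ equal to $1$ on $[-1,1]$, so that $G(\lambda)=G(\lambda)f((\lambda-\tau)/\rho_0)$.

*Step I: away from the points $\xi_j$.* Let $\psi_j(\xi)$ equal $1$ on $\mathsf B(\xi_j,r_1/10)$ and be supported in $\mathsf B(\xi_j,r_1/5)$. The operator $f((A-\tau)/\rho_0)(1-\sum\psi_j)$ is a sum of $O(\ell^C)$ cutoffs. Each lives in a set $X(\xi_0)$, where $\xi_0\in\Sigma$ is at distance at least $r_1/20$ from all $\xi_j$.

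At such a point $v=\nabla A^0(\xi_0)$ makes an angle at least $cr_1$ with the line $\mathbb Ry$. So $|y-tv|\ge c'r_1(|y|+|t|)$ for all $t$. Since $1/q=o(r_1)$, Propositions 2.8 and 3.1 show that these cutoffs contribute $O(h^\infty)$.

*Step II: away from the points $\xi_j'$.* By Proposition 2.6(iii), formula (2.6) and cyclicity,

$$\operatorname{Tr}(G(A)\psi_j\mathcal T_y)=\operatorname{Tr}(G(H_j)\Psi_j\mathcal T_y)+O(h^\infty),\qquad\Psi_j=U_j\psi_jU_j^*.$$

Here $\Psi_j\equiv1$ on $\mathsf B(\xi_j,r_1/20)$, and $\Psi_j$ lives in $\mathsf B(\xi_j,r_1/4)$.

Let $\psi_j'$ equal $1$ on $\mathsf B(\xi_j',cr_2/2)$ and be supported in $\mathsf B(\xi_j',cr_2)$, with $c$ from Corollary 2.5. The cutoff $f((H_j-\tau)/\rho_0)(\Psi_j-\psi_j')$ lives where

$$|\xi-\xi_j|\le r_1/4,\qquad E_j(\xi)-\tau=O(\rho_0),\qquad|\xi-\xi_j'|\ge cr_2/2.$$

There $\nabla E_j$ makes an angle at least $c'r_2$ with $\mathbb Ry$. Split this cutoff into pieces living in the small balls of Proposition 2.6(ii). They are confined to balls of radius $CK/R=o(r_2)$. By Proposition 3.1 they contribute $O(h^\infty)$.

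*Step III: the main term.* It remains to compute $\operatorname{Tr}(G(H_j)\psi_j'\mathcal T_y)$. By Corollary 2.5 and (2.6) we may replace $H_j$ by its model at $(\xi_j',r_2)$. We then conjugate the model to $\tilde E_j(hD)$. Up to $O(h^\infty)$ the trace becomes

$$(2\pi h)^{-d}\int G(\tilde E_j(\xi))\,b_j(\xi)\,e^{iy\cdot\xi/h}\,d\xi,$$

where $b_j$ is the $x$-average of the symbol of the conjugated $\psi_j'$. It is a cutoff, it is $\equiv1$ on $\mathsf B(\xi_j',cr_2/4)$, and it lives in $\mathsf B(\xi_j',2cr_2)$.

In this integral $g_{\rho_0}$ contributes $O(h^\infty)$, by integration by parts. Replacing $g_\rho$ by the indicator function of $(-\infty,\tau)$ costs $O(\rho h^{-d})=O(h^2)$. Repeated integration by parts along $y_0$ reduces the integral to the surface (3.4), with leading factor $\pm(1+o(1))h/(i|y|)$.

On that surface the phase is

$$\mathrm{const}+\frac{|y|r_2^2}h\Bigl(\tfrac12\eta_\perp\cdot f_j''\eta_\perp+o(1)\Bigr),$$

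with $o(1)$ in $C^\infty$, because $y$ is admissible. The large parameter is at least $h^{-1}\ell^{-C}$, and the derivatives of the amplitude are bounded by powers of $\ell$. There is a single critical point. It lies at $\eta_\perp=o(1)$, where $b_j\equiv1$.

Stationary phase now gives the $j$-th term of (3.6), with $|a_j|=(2\pi)^{-(d+1)/2}|\det f_j''|^{-1/2}$. The argument of $a_j$ depends only on the signs of $f_j''$ and of $\nu\cdot\nabla A^0(\xi_j)$. $\square$

## 3.4. Antipodal points

We must show that the terms in (3.6) do not cancel for all $y$. This difficulty is present already for the free Laplacian, where it is handled in [PS1] by taking differences of the phase.

By (1.5), the quadratic forms $e\mapsto e_\perp\cdot\bigl((f_j'')^{-1}-(f_1'')^{-1}\bigr)e_\perp$, $j\ge2$, are non-zero. Fix $e\in\Gamma$ at which none of them vanishes. Put

$$\varphi_j(t)=h^{-1}(S_j-S_1)(ty_0+e).$$

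By homogeneity and Taylor's formula,

$$S_j(ty_0+e)=tS_j(y_0)+\partial_eS_j(y_0)+\frac1t\int_0^1(1-z)\,\partial_e^2S_j\Bigl(y_0+\frac{ze}t\Bigr)dz.$$

Fix an integer $\mu\ge2$ and put $t_*=(L_1h)^{-1/\mu}$. This number exceeds every power of $\ell$. So for integers $t\in[t_*,2t_*]$ the vectors $ty_0+e$ are admissible. On this interval (3.5) gives

$$|\varphi_j^{(\mu)}(t)|\asymp\frac1{L_1h\,t_*^{\mu+1}}=\frac1{t_*}\qquad(j\ge2).$$

We use van der Corput's test [T, Theorem 5.13]. If $|\varphi^{(\mu)}|\asymp\Lambda$ on an interval of length $t_*\ge1$, then the sum of $e^{i\varphi(t)}$ over the integers in it is

$$O\bigl(t_*\Lambda^{1/(2^\mu-2)}+t_*^{1-2^{2-\mu}}\Lambda^{-1/(2^\mu-2)}\bigr).$$

For $\Lambda=1/t_*$ this is $o(t_*)$.

Thus the mean of $\sum_ja_je^{i\varphi_j(t)}$ over these integers tends to $a_1$. For one of them the sum in (3.6) has modulus at least $|a_1|/2$. The corresponding $y$ has $|y|\le CL_1t_*$. Taking $\mu$ large, we conclude that

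$$|\mathsf N_y(\tau)|\ge h^{-(d-1)/2+\sigma/2}\qquad\text{for some }y\in\Gamma\setminus0.\tag{3.7}$$

*Proof of Theorems 1.3 and 1.1.* By uniformity it suffices to take $\lambda=\tau$. Since $y\ne0$, for every constant $n_0$

$$|\mathsf N_y(\tau)|\le(2\pi)^{-d}\int_{\mathcal O^*}|\mathsf N(\tau,k)-n_0|\,dk.\tag{3.8}$$

So $\max_k\mathsf N(\tau,k)-\min_k\mathsf N(\tau,k)\ge c|\mathsf N_y(\tau)|$. If $n$ exceeds the minimum and does not exceed the maximum, then $\lambda_n(k')<\tau\le\lambda_n(k'')$ for some $k',k''$. Hence $\tau$ lies in the $n$-th band. Together with (3.7) this proves the first assertion.

Now let $n_0=\max_k\mathsf N(\tau-\zeta,k)$. Suppose that $\mathsf N(\tau+\zeta,k)\ge n_0$ for all $k$. Then both $n_0$ and $\mathsf N(\tau,k)$ lie between $\mathsf N(\tau-\zeta,k)$ and $\mathsf N(\tau+\zeta,k)$. By (3.8) and (1.9),

$$|\mathsf N_y(\tau)|\le C\zeta h^{-d}=Ch^{-(d-1)/2+\sigma},$$

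which contradicts (3.7). So $\lambda_{n_0}(k)\ge\tau+\zeta$ for some $k$. By the definition of $n_0$, also $\lambda_{n_0}(k)<\tau-\zeta$ for some $k$. The $n_0$-th band therefore contains $[\tau-\zeta,\tau+\zeta]$. $\square$

## 3.5. Proof of Corollary 1.2

In all three cases $\tau=1$ and $\Sigma$ is the unit sphere.

(i) Take $p=1/a$ and $h=E^{-1/2}$. After multiplication by $h^2$ the operator has the form (1.1) with analytic symbols. The bound $E\le\exp(\varepsilon^{-a})$ implies (1.7). So the spectrum contains $[E_0,\exp(\varepsilon^{-a})]$, with $E_0$ independent of $\varepsilon$.

For the free Laplacian every $E>0$ is interior to a band. Indeed, there is $k$ for which exactly one $\theta\in\Gamma^*$ satisfies $|k+\theta|^2=E$, and this simple eigenvalue has non-zero gradient. The perturbation multiplies each band function by $1+O(\varepsilon)$. By compactness, $[0,E_0]$ remains covered for small $\varepsilon$.

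(ii) Take $h=E^{-1/2}$ and $\varepsilon=\beta/E$. If $E\ge C\beta(\log\beta)^p$ with $C$ large, then (1.7) holds and $h\le h_0$.

(iii) Multiply the operator by $h^{2m}$. Let $\psi_0(\xi)$ be smooth, equal to $1$ near $0$ and with small support. Let $W_0$ be the operator with semiclassical symbol $\psi_0(\xi)h^{2m}W(x,\xi/h)$. We get $A+W_0$, where $A$ satisfies the assumptions of Theorem 1.3. By Schur's test in the Fourier representation, $\|W_0\|=o(1)$.

Take cutoffs $\psi_1(\xi),\psi_2(\xi),\dots$ supported in $|\xi|^{2m}<\frac14$, each equal to $1$ near the support of the previous one. Then $\psi_iW_0\approx W_0\approx W_0\psi_i$ for $i\ge1$. Let $u$ be a normalized Bloch eigenfunction of $A+tW_0$, $0\le t\le1$, with eigenvalue $\lambda\in[\frac34,\frac54]$. Then

$$\tfrac14\|\psi_iu\|^2\le\bigl((\lambda-A-tW_0)\psi_iu,\psi_iu\bigr)\le\bigl(Ch\|\psi_{i+1}u\|+O(h^\infty)\bigr)\|\psi_iu\|.$$

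Iteration gives $\|W_0u\|=O(h^\infty)$. So $W_0$ moves the band functions near $1$ by $O(h^\infty)$, which is less than the overlap in Theorem 1.3. Hence $h^{-2m}$ lies in the spectrum for all small $h$. Only finitely many bands meet a bounded interval, so the number of gaps is finite. $\square$

# 4. Discussion

## 4.1. The exponent $p$

For analytic symbols and $d\ge3$, condition (1.7) says that every power of $1/h$ is shorter than the classical stability time $\exp(\varepsilon^{-a})$ of [ZZ], for some $a<1/(2(d-2))$. That exponent is optimal. U. Bessi [Be] and K. Zhang [Z] constructed analytic systems with Arnold diffusion on the time scale $\exp(C\varepsilon^{-1/(2(d-2))})$. So for $p<2(d-2)$ one cannot expect Proposition 2.8 to hold.

We have not shown that gaps appear when $p<2(d-2)$. Nor do we prove the conjecture for a fixed operator with variable principal part: Corollary 1.2(i) says nothing about energies above $\exp(\varepsilon^{-a})$. Note also that we need more regularity than [I2], where smooth symbols suffice.

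## 4.2. Condition (1.5)

This condition is used only in Subsection 3.4. Without it, Proposition 3.2 still holds for every Diophantine direction $\nu$. A gap then forces the contributions of the antipodal points to cancel, up to $o(1)$, for all admissible $y$.

## 4.3. Differentiability

In [I2, §4.3] Ivrii raises the question whether $\mathsf N_0'(\lambda)=(\kappa_0'(\lambda)+o(1))h^{-d}$. By Theorem 1.4, throughout the range (1.7) this holds after averaging over any window of polynomial length:

$$\frac{\mathsf N_0(\lambda+\rho)-\mathsf N_0(\lambda)}\rho=(\kappa_0'(\lambda)+o(1))h^{-d}\qquad(h^M\le\rho=o(1)).$$

We make no claim about the pointwise derivative. Averaged asymptotics alone allow gaps of length $O(h^\infty)$, and it is (3.7) that excludes them.
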